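\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}
\def\CC{\mathcal{C}}
\def\MM{\mathcal{M}}
\def\ZZ{\mathbb{Z}}
\def\ve{\varepsilon}
\def\nd{\,\mathrm{d}}
\def\sumx{\sideset{}{^\star}\sum}

\begin{document}

\title{Hybrid sub-Weyl bound for $p$-power twisted $\mathrm{GL}(2)$ $L$-functions, uniform in the prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a fixed holomorphic or Maass newform, and let $\chi$ be primitive modulo $q=p^{\gamma}$, where $p\geqslant5$ does not divide the level of $g$. For $\gamma=4,7,8$ and all $\gamma\geqslant10$ we prove
$$L(1/2+it,g\otimes\chi)\ll_{g,\ve}((1+|t|)q)^{1/3-\delta+\ve}$$
with $\delta=1/1560$, and with $\delta=1/480$ if $4\mid\gamma$. The implied constant is independent of $p$, so the Weyl exponent is already beaten for the conductor $p^4$. The same proof applies to Dirichlet $L$-functions.
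\end{abstract}

\subjclass[2010]{11F66, 11M06}
\keywords{$L$-functions, subconvexity, Weyl barrier, amplification}
\maketitle

\section{Introduction}

\subsection*{Backgrounds}

Let $\chi$ be a primitive character modulo $q$, and put $T=1+|t|$. The Weyl bound
\begin{equation}\label{eq:weyl1}
L(1/2+it,\chi)\ll_{\ve}(qT)^{1/6+\ve}
\end{equation}
is known for every $\chi$ by the work of Petrow and Young \cite{PY}. Smaller exponents are rare. Bourgain \cite{Bourgain} obtained $13/84$ for $\zeta(s)$. For $q=p^{\gamma}$, Mili\'cevi\'c \cite{Mil} reached about $0.1645$ in the $q$-aspect at the cost of a fixed power of $p$, which improves on \eqref{eq:weyl1} when the depth $\gamma$ is large.

For a fixed newform $g$ on $\mathrm{GL}_2$, the analogue of \eqref{eq:weyl1} has exponent $1/3$. Good \cite{Good} proved it in the $t$-aspect for holomorphic forms of full level; see \cite{BMN} for general level. For arbitrary $\chi$, Bykovski\u{\i} \cite{Byk} and Blomer and Harcos \cite{BH} obtained the Burgess exponent $3/8$ in the $q$-aspect. For $q=p^{\gamma}$, the exponent $1/3$ (again up to a power of $p$) is due to Blomer and Mili\'cevi\'c \cite{BM}, with another proof by Munshi and Singh \cite{MS}. Gao, Luo, and Qi \cite{GLQ} combined the two aspects: for holomorphic $g$ of level $M$ and $p\nmid2M$,
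\begin{equation}\label{eq:GLQ}
L(1/2+it,g\otimes\chi)\ll_{g,\ve}T^{1/3+\ve}p^{(\gamma-\lfloor\gamma/3\rfloor)/2+\ve\gamma}.
\end{equation}

Going below $1/3$ has proved difficult. Holowinsky, Munshi, and Qi \cite{HMQ}, and Ghosh and Mallesham \cite{GM} in the depth aspect, did so for sums that are too short to control the $L$-function. The barrier was crossed in the $t$-aspect by Holowinsky, Munshi, Sharma, and Streipel \cite{HMSS}, who showed for $g$ of full level that
\begin{equation}\label{eq:HMSS}
L(1/2+it,g)\ll_{g,\ve}T^{1/3-1/174+\ve}.
\end{equation}
Here we cross it in $t$ and $q$ simultaneously, with no loss in $p$ and without asking the depth to be large.

\subsection*{Main results}

Let $g$ be a Hecke-normalized cuspidal newform, holomorphic or Maass, of level $M$ and nebentypus $\xi$, with Hecke eigenvalues $\lambda_g(n)$. We also allow $g$ to be the Eisenstein series $\partial_sE(z,s)|_{s=1/2}$. In that case $M=1$, $\lambda_g$ is the divisor function, and $L(s,g\otimes\chi)=L(s,\chi)^2$.

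\begin{thm}\label{thm:main}
Let $p\nmid6M$ be prime, let $\gamma\geqslant3$, $\gamma\neq5$, and let $\chi$ be primitive modulo $q=p^{\gamma}$. Then
\begin{equation}\label{eq:main}
L(1/2+it,g\otimes\chi)\ll_{g,\ve}\frac{(qT)^{1/3+\ve}}{\Lambda^{1/120}},\qquad\Lambda=p^{\gamma-3\lceil\gamma/4\rceil}\,T^{1/4}.
\end{equation}
The implied constant depends only on $g$ and $\ve$.
\end{thm}

If $4\mid\gamma$, then $\Lambda=(qT)^{1/4}$ and the exponent is $1/3-1/480$. If $\gamma=4,7,8$ or $\gamma\geqslant10$, then $\Lambda\geqslant(qT)^{1/13}$ and the exponent is at most $1/3-1/1560$. We deduce Theorem \ref{thm:main} in \S\ref{sec:last} from a bound for smooth sums.

\begin{thm}\label{thm:sum}
Keep the assumptions of Theorem {\rm\ref{thm:main}}. Let $V\in C_c^{\infty}[1,2]$ satisfy $V^{(i)}\ll_i1$, and put
$$S(N)=\sum_{n}\lambda_g(n)\chi(n)n^{-it}V(n/N).$$
Then $S(N)\ll_{g,\ve}N^{1/2}(qT)^{1/3+\ve}\Lambda^{-1/120}$ for $N\leqslant(qT)^{1+\ve}$.
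\end{thm}

The Eisenstein case gives an improvement of \eqref{eq:weyl1} at bounded depth.

\begin{cor}\label{cor}
For $p\geqslant5$ and $\gamma$, $\chi$, $\Lambda$ as above,
$$L(1/2+it,\chi)\ll_{\ve}(qT)^{1/6+\ve}\Lambda^{-1/240}.$$
In particular, $L(1/2,\chi)\ll_{\ve}q^{1/6-1/960+\ve}$ for $q=p^4$.
\end{cor}

We describe the proof for $q=p^4$ and $t=0$. View $g$ as a form of level $Mp^3$ and amplify it with primes of size $L$. After Poisson summation, $|L(1/2,g\otimes\chi)|^2$ is essentially at most
$$\frac{p^3}{L}+\frac{p^{1/2}}{L^3}\Bigg|\sum_{\nu\sim p^2L^2}\sum_{\ell\sim L^2}\mathsf A(\nu-p^2\ell)\,\mathsf B(\nu)\,\mathsf C(\ell)\,\chi\bigg(\frac{1+p\sqrt{\ell/\nu}}{1-p\sqrt{\ell/\nu}}\bigg)\Bigg|,$$
with $p$-adic square roots and divisor-bounded $\mathsf A,\mathsf B,\mathsf C$. This is a bilinear form in $\mathsf A$ and $\mathsf B$. Its matrix $\MM$ is a band matrix on each progression modulo $p^2$. The trace of $(\MM\MM^*)^2$ can save at most $L^{1/2}$, which gives exactly the Weyl exponent, so we use the trace of $(\MM\MM^*)^3$. Its phase has two terms. When the first vanishes, the second splits into three linear factors (Lemma \ref{lem:factor}), and this makes the required counting elementary and uniform in $p$.

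Several ingredients are borrowed. Amplification is due to Duke, Friedlander, and Iwaniec \cite{DFI}. Amplifying a fixed form inside a family of larger level goes back to \cite{Byk,BH}. The test function in \S\ref{sec:poincare} imitates the analytic newvectors used by Blomer, Jana, and Nelson \cite{BJN}. Guth and Maynard \cite{GuM} used the trace of a cube to study large values of Dirichlet polynomials. Continuous trilinear forms of the above shape appear in \cite{Li,GGX}.

\subsection{Comparison with earlier results}

For small depth, the exponents of $q$ are as follows.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
\gamma&4&7&8&10&12\\\hline
\eqref{eq:GLQ}&\frac38&\frac5{14}&\frac38&\frac7{20}&\frac13\\
\eqref{eq:main}&\frac13-\frac1{480}&\frac13-\frac1{840}&\frac13-\frac1{480}&\frac13-\frac1{1200}&\frac13-\frac1{480}
\end{array}$$
We know of no earlier sub-Weyl bound for the conductor $p^4$, in degree one or two.

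The result has limits. In the $t$-aspect alone, \eqref{eq:HMSS} is stronger. For $\gamma=3,6,9$, the bound \eqref{eq:main} is sub-Weyl in $t$ but only of Weyl strength in $q$. The depths $1$, $2$, $5$ are not covered; in particular, we make no progress on the Weyl bound for prime conductors.

\subsection*{Notation}

Put $\CC=qT$, which we may assume large. The value of $\ve>0$ may change from line to line. We write $A\preceq B$ for $A\ll\CC^{\ve}B$, and $y\sim Y$ for $y/Y\in[1,2]$. A quantity is \emph{negligible} if it is $O_i(\CC^{-i})$ for every $i$. A smooth function is \emph{inert} if it stays bounded under repeated application of $y\,\partial/\partial y$ in each variable $y$. Let $e(y)=e^{2\pi iy}$, and let $\psi$ be the character of $\mathbb Q_p/\ZZ_p$ with $\psi(n/p^h)=e(n/p^h)$.

With $m=\lceil\gamma/4\rceil$, define for the places $v=p,\infty$
$$\CC_p=q,\quad\CC_{\infty}=T,\quad R_p=p^m,\quad R_{\infty}=T^{1/4},\quad\Lambda_v=\CC_v/R_v^3,\quad D_v=\CC_v/R_v.$$
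Let $R=R_pR_{\infty}$ and $D=D_pD_{\infty}$; note that $\Lambda=\Lambda_p\Lambda_{\infty}$. The assumption on $\gamma$ says that $\gamma\geqslant3m$. Thus
\begin{equation}\label{eq:par}
1\leqslant\Lambda_v\leqslant R_v,\qquad D_v=R_v^2\Lambda_v,
\end{equation}
and Theorem \ref{thm:sum} asserts that $|S(N)|^2\preceq NR^2\Lambda^{13/20}$.

\section{Preliminaries}

For primes $\ell\nmid M$ we have the Hecke relation
\begin{equation}\label{eq:hecke}
\lambda_g(\ell)\lambda_g(r)=\lambda_g(\ell r)+\xi(\ell)\lambda_g(r/\ell).
\end{equation}
Moreover, for large $L$,
\begin{equation}\label{eq:lower}
\sum_{\ell\sim L\text{ prime},\ \ell\nmid2pM}|\lambda_g(\ell)|\gg_{g,\ve}L^{1-\ve}.
\end{equation}
This is clear for the Eisenstein series. For cusp forms it follows by H\"older's inequality from the Rankin--Selberg prime number theorem $\sum_{\ell\leqslant L}|\lambda_g(\ell)|^2\log\ell=(1+o(1))L$ and the bound $\sum_{\ell\leqslant L}|\lambda_g(\ell)|^4\ll L^{1+\ve}$, which comes from Rankin--Selberg theory for the adjoint lift \cite{GJ}.

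\subsection{An inequality of Petersson type}\label{sec:poincare}

\begin{lem}\label{lem:petersson}
There is an inert function $U(x)$, vanishing for $x<D_{\infty}$, with the following property. Put $H(x)=x^{-1/2}e(-2x)U(x)$. For every sequence $(a_n)$ supported on $1\leqslant n\leqslant\CC^2$,
$$\Big|\sum_na_n\lambda_g(n)\Big|^2\preceq D\Big(\sum_n|a_n|^2+|\Sigma|\Big),$$
where
$$\Sigma=\sum_{\substack{c\geqslant1\\2MD_p\mid c}}\frac1c\sum_{n_1,n_2}a_{n_1}\overline{a_{n_2}}\,H\Big(\frac{\sqrt{n_1n_2}}c\Big)\sumx_{z\,(\mathrm{mod}\,c)}\overline\xi(z)\,e\Big(\frac{n_1z+n_2\bar z}c\Big).$$
\end{lem}

\begin{proof}
Let $G=\mathrm{SL}_2(\mathbb R)$, $\Gamma=\Gamma_0(2MD_p)$, $\mathbf n(u)=\big(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\big)$, and $\mathbf a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$. For $h=\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\in G$ we use the Haar measure $\mathrm db\nd c\nd d/|d|$. The usual lift $\phi$ of $g$ to $G$ satisfies $\phi(\delta h)=\xi(d_{\delta})\phi(h)$ for $\delta\in\Gamma$, and
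$$\int_0^1\phi(\mathbf n(u)h)e(-nu)\nd u=\lambda_g(n)n^{-1/2}W(\mathbf a(n)h)\qquad(n\geqslant1).$$
Here $W(h)e(-b/d)$ is a fixed continuous function of $(c,d)$ for $d>0$, and it is non-zero at some point $(0,d_*)$. Fix non-negative bump functions $F$ and $w$ with sufficiently small supports around $d_*$ and $0$. Define
$$\varphi(h)=e\Big(\frac bd\Big)F(d)D_{\infty}w\Big(\frac{D_{\infty}c}d\Big),\qquad\mathcal P(h)=\sum_n\frac{\overline{a_n}}{\sqrt n}\sum_{\delta\in\mathbf n(\ZZ)\backslash\Gamma}\overline\xi(d_{\delta})\varphi(\mathbf a(n)\delta h).$$
Unfolding gives $\langle\phi,\mathcal P\rangle=\sum_na_n\lambda_g(n)\cdot\iint W\overline\varphi\nd c\nd d$, and the integral is $\gg1$ in absolute value. The index of $\Gamma$ is $O(D_p)$, and $\mathcal P$ is supported on points of invariant height $O(\CC^2)$. So the integral of $|\phi|^2$ over the support of $\mathcal P$ is $\preceq D_p$, also in the Eisenstein case. By Cauchy's inequality it remains to compute $\|\mathcal P\|^2$.

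We unfold once more. The matrices $\delta$ with lower left entry $0$ contribute $O(D_{\infty}\sum|a_n|^2)$. The contributions of the entries $c$ and $-c$ are complex conjugate. By the Bruhat decomposition, the entries $c>0$ contribute $D_{\infty}\Sigma$, with
$$H(x)=\frac1{xD_{\infty}}\int_G\varphi\Big(\big(\begin{smallmatrix}0&-x\\1/x&0\end{smallmatrix}\big)h\Big)\overline{\varphi(h)}\nd h.$$
Substitute $b=xsd$, use $a/b=c/d+1/bd$, and put $w_2(y)=\int w(u+y)w(u)\nd u$. Then
$$H(x)=\int_0^{\infty}e\Big(-x\Big(s+\frac1s\Big)\Big)\int_0^{\infty}F(sy)F(y)\,w_2\Big(\frac{D_{\infty}}{xsy^2}\Big)\,y\nd y\nd s.$$
This vanishes for $x<D_{\infty}$, as $w$ has small support. Stationary phase at $s=1$ shows that $H$ has the stated shape.
\end{proof}

\subsection{A $p$-adic stationary phase lemma}

Since $\chi$ is primitive, there is a unit $\omega\in\ZZ_p^{\times}$ such that
\begin{equation}\label{eq:post}
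\chi(1+u)=\psi(\omega\log(1+u)/q)\qquad(u\in p\ZZ_p).
\end{equation}
The next lemma is the non-degenerate case of \cite[Lemmas 12.2, 12.3]{IK}.

\begin{lem}\label{lem:padic}
Let $h\geqslant2$, and let $f$ be a Laurent series whose coefficients lie in $\ZZ_p$ and tend to zero. Suppose that the zeros of $f'$ in $\mathbb F_p^{\times}$ are simple. Then
$$\sumx_{z\,(\mathrm{mod}\,p^h)}\psi\Big(\frac{f(z)}{p^h}\Big)=\zeta\,p^{h/2}\sum_{\substack{z\in\ZZ_p^{\times}\\f'(z)=0}}\Big(\frac{f''(z)}p\Big)^h\psi\Big(\frac{f(z)}{p^h}\Big),$$
where $\zeta$ depends only on $p^h$, and $|\zeta|=1$.
\end{lem}

\subsection{A bilinear inequality for band matrices}

\begin{lem}\label{lem:band}
Let $Q\geqslant1$ be an integer and $Y\geqslant1$. Let $\MM(\nu,n)$ be a finitely supported matrix on $\ZZ\times\ZZ$ which vanishes unless $\nu-n=Q\ell$ for an integer $\ell\in[Y,4Y]$. Then
$$\sum_{\nu,n}\mathsf B(\nu)\MM(\nu,n)\mathsf A(n)\ll Y^{1/6}\,\|\mathsf A\|_3\,\|\mathsf B\|_2\,\big(\tr(\MM\MM^*)^3\big)^{1/6}.$$
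\end{lem}

\begin{proof}
Split the rows into blocks $I$, each made of $\lceil Y\rceil$ consecutive terms of a progression modulo $Q$. The rows in $I$ meet a set $I'$ of $O(Y)$ columns, and each column lies in $O(1)$ sets $I'$. Let $s_I$ be the operator norm of the rows in $I$. Then $s_I^2=\langle\MM\MM^*e_I,e_I\rangle$ for a unit vector $e_I$ supported on $I$. These vectors are orthonormal, so Jensen's inequality gives $\sum_Is_I^6\leqslant\tr(\MM\MM^*)^3$. The sum in the lemma is at most
$$\sum_Is_I\|\mathsf B1_I\|_2\|\mathsf A1_{I'}\|_2\ll Y^{1/6}\sum_Is_I\|\mathsf B1_I\|_2\|\mathsf A1_{I'}\|_3.$$
Now apply H\"older's inequality with exponents $6$, $2$, $3$.
\end{proof}

\section{Application of the amplifier}

Fix $V$, and let $\mathfrak S$ be the supremum of $|S(N)|/\sqrt N$ over $0<N\leqslant\CC^{1+\ve}$. Put
\begin{equation}\label{eq:L}
L=\CC^{\ve}\Lambda^{7/20},\qquad Y=L^2.
\end{equation}
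From now on $\ell_1,\ell_2$ (until \S\ref{sec:trace}) denote primes as in \eqref{eq:lower}. Choose $\eta_{\ell_1}$ of modulus one with $\eta_{\ell_1}\lambda_g(\ell_1)=|\lambda_g(\ell_1)|$, and let
$$a_n=\sum_{\ell_1r=n}\eta_{\ell_1}\chi(r)r^{-it}V(r/N).$$
Then $\sum|a_n|^2\preceq NL$. By \eqref{eq:hecke},
$$S(N)\sum_{\ell_1}|\lambda_g(\ell_1)|=\sum_na_n\lambda_g(n)+\sum_{\ell_1}\eta_{\ell_1}\xi(\ell_1)\chi(\ell_1)\ell_1^{-it}S(N/\ell_1).$$
The last sum is $O(\sqrt{NL}\,\mathfrak S)$. Take $N$ with $|S(N)|\geqslant\frac12\sqrt N\mathfrak S$. Since $L$ is large, \eqref{eq:lower} lets us absorb that sum into the left side. Lemma \ref{lem:petersson} then yields
\begin{equation}\label{eq:start}
\mathfrak S^2\preceq\frac DL+\frac{D|\Sigma|}{NL^2}.
\end{equation}
The first term is at most $R^2\Lambda^{13/20}$, as required.

\section{Application of Poisson summation}

In $\Sigma$ write $n_1=\ell_1r_1$, $n_2=\ell_2r_2$, and $c=p^jc'$ with $p\nmid c'$. Thus $j\geqslant\gamma-m\geqslant2$ and $2M\mid c'$. Put
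$$\ell=\ell_1\ell_2,\qquad\mu=\max(\gamma-j,0),\qquad\kappa=\max(j-\gamma,0),\qquad Q=p^{2\mu}.$$
Expand $\chi(r_1)$ and $\overline\chi(r_2)$ by Gauss sums into the characters $e(u_1r_1/q)$ and $e(-u_2r_2/q)$, and apply Poisson summation to $r_1$ and $r_2$. The variables $u_1,u_2$ then run over $\ZZ$. We replace them by
$$a=p^{\mu}\ell_1z+p^{\kappa}c'u_1,\qquad d=p^{\mu}\ell_2\bar z-p^{\kappa}c'u_2.$$
The result is
\begin{equation}\label{eq:poisson}
\Sigma=\frac{N^2}q\sum_{\ell_1,\ell_2}\eta_{\ell_1}\overline{\eta_{\ell_2}}\sum_c\frac1c\sum_{a,d\in\ZZ}\mathfrak C\cdot\mathcal J,
\end{equation}
where
\begin{gather*}
\mathfrak C=\sumx_{z\,(\mathrm{mod}\,c)}\overline\xi(z)\,\overline\chi\Big(\frac{a-p^{\mu}\ell_1z}{p^{\kappa}c'}\Big)\chi\Big(\frac{p^{\mu}\ell_2\bar z-d}{p^{\kappa}c'}\Big),\\
\mathcal J=\iint V(y_1)\overline{V(y_2)}\,(y_2/y_1)^{it}H(x\sqrt{y_1y_2})\,e(Ay_1+By_2)\nd y_1\nd y_2,\\
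x=N\sqrt\ell/c,\qquad A=xa/\sqrt{Q\ell},\qquad B=xd/\sqrt{Q\ell}.
\end{gather*}
Here $\chi$ is zero at non-integers. Only $x\geqslant D_{\infty}/2$ contributes, so $c\leqslant\CC^{O(1)}$. The main variable will be
$$\nu=Q\ell-ad,\qquad\text{for which}\qquad x^2-AB=x^2\nu/Q\ell.$$

\subsection{Evaluation of the character sum $\mathfrak C$}

By the Chinese remainder theorem,
$$\mathfrak C=\mathfrak r\,\overline\xi(a)\xi(p^{\mu}\ell_1)\,\mathfrak K,\qquad\mathfrak K=\sumx_{z\,(\mathrm{mod}\,p^j)}\overline\chi\Big(\frac{a-p^{\mu}z}{p^{\kappa}}\Big)\chi\Big(\frac{p^{\mu}\ell\bar z-d}{p^{\kappa}}\Big),$$
where $\mathfrak r$ counts the units $z$ modulo $c'$ with $p^{\mu}\ell_1z\equiv a$ and $p^{\mu}\ell_2\bar z\equiv d$. Hence $\mathfrak C=0$ unless $p^{\kappa}c'\mid\nu$, which we now assume. As $c'$ is even, $ad$ is odd, and so $ad\neq0$. Moreover,
\begin{equation}\label{eq:r}
\mathfrak r=1\ \text{ if }(\ell,c')=1,\qquad\mathfrak r\leqslant(\ell_1,\ell_2)\ \text{ in all cases.}
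\end{equation}

\begin{lem}\label{lem:K}
{\rm(1)} If $\mu\geqslant1$, then for some $\zeta$ of modulus one depending only on $\chi$ and $j$,
$$\mathfrak K=\zeta\,p^{j/2}\,\overline\chi(a)\chi(d)\sum_{\substack{w\in\ZZ_p^{\times}\\\nu w^2=\ell}}\Big(\frac wp\Big)^j\psi\Big(\frac{2\omega}q\artanh(p^{\mu}w)\Big).$$

{\rm(2)} Let $\mu=0$ and $a=p^{\sigma}a'$ with $p\nmid a'$. Then $\mathfrak K=\overline\chi(a')^2\,\mathfrak K_{\sigma,\kappa}(\nu,\ell)$, where $\mathfrak K_{\sigma,\kappa}$ has period $qp^{\sigma+\kappa}$ in $\nu$ and
$$|\mathfrak K_{\sigma,\kappa}(\nu,\ell)|\leqslant2R_p^2E(\nu),\qquad E(\nu)=(\nu/p^{\kappa},p^{\kappa},p^{\gamma_0}),\quad\gamma_0=\lfloor\gamma/2\rfloor.$$
\end{lem}

\begin{proof}
(1) Both sides vanish if $p\mid ad$. Otherwise replace $z$ by $az$ and take out the factor $\overline\chi(a)\chi(-d)$. By \eqref{eq:post}, what remains is the sum in Lemma \ref{lem:padic} with $h=j$ and
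$$f(z)=\frac{\omega}{p^{\mu}}\log\frac{1-p^{\mu}\ell/adz}{1-p^{\mu}z}\equiv\omega\Big(z-\frac{\ell}{adz}\Big)\pmod p.$$
The critical points solve $adz^2-2p^{\mu}\ell z+\ell=0$, so they are $z=w/(1+p^{\mu}w)$ with $\nu w^2=\ell$. At such a point the argument of the logarithm is $(1+p^{\mu}w)/(1-p^{\mu}w)$, and $f''(z)\equiv2\omega/w\pmod p$.

(2) Put $z=a-p^{\kappa}u$ and $b=\nu/p^{\kappa}$. Then
$$\mathfrak K=\sum_{u\,(\mathrm{mod}\,q)}\overline\chi(u)\,\overline\chi(a-p^{\kappa}u)\,\chi(b+du).$$
Replacing $u$ by $a'u$ gives the factorization, where $\mathfrak K_{\sigma,\kappa}$ is this sum with $a=p^{\sigma}$ and $d=(\ell-\nu)/p^{\sigma}$. We extend it by zero when $b$ or $d$ is not integral. The periodicity is then clear.

Splitting the sum into classes modulo $p^{\gamma-\gamma_0}$ shows that $|\mathfrak K|$ is at most $p^{\gamma-\gamma_0}\leqslant R_p^2$ times the number of units $u$ modulo $p^{\gamma_0}$ with
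$$p^{\kappa}du^2+2\nu u-ab\equiv0\pmod{p^{\gamma_0}}.$$
We claim that there are at most $2E(\nu)$. The discriminant is $4\nu\ell$, which settles the case $p\nmid\nu$. The claim is trivial if $E(\nu)=p^{\gamma_0}$. In the remaining case $p\nmid ad$. After division by $E(\nu)$, the middle coefficient is divisible by $p$, and one of the other two is a unit. So the unit roots modulo $p$ are simple, and Hensel's lemma proves the claim.
\end{proof}

\subsection{Estimates for the integral $\mathcal J$}

We have $\mathcal J=x^{-1/2}I$ for an integral of the form
\begin{equation}\label{eq:I}
I=\iint W(y_1,y_2,x)\,(y_2/y_1)^{it}\,e\big(Ay_1+By_2-2x\sqrt{y_1y_2}\big)\nd y_1\nd y_2,
\end{equation}
where $W$ is inert and supported on $y_1,y_2\asymp1$.

\begin{lem}\label{lem:I}
Let $1\ll x\leqslant\CC^{O(1)}$.

{\rm(1)} $I$ is negligible, with rapid decay in $|A|+|B|$, unless $A,B\preceq T+x$ and $x^2-AB\preceq T^2+x$.

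{\rm(2)} $(x\,\partial/\partial x)^iI\ll_ix^i(T^2+x)^{-1/2}$ for $i\geqslant0$.

{\rm(3)} Let $x\ll T\CC^{-\ve}$. Then $I$ is negligible unless $A/t$ and $-B/t$ are positive and $\asymp1$. In that case, up to a negligible error,
$$I=T^{-1}e\Big(-\frac{|t|}{\pi}\artanh\frac x{\sqrt{x^2-AB}}\Big)W_{A,B}(x),$$
with $W_{A,B}$ inert, uniformly in $A$ and $B$.
\end{lem}

\begin{proof}
In the coordinates $y_1=rs$, $y_2=r/s$, the oscillating factor is $s^{-2it}e(rf(s))$ with $f(s)=As+B/s-2x$.

(1) The first condition follows by partial integration in $y_1$ or $y_2$. So assume $|A|,|B|\leqslant\CC^{\ve}(T+x)$. Put $Z=(T^2+x)^{1/2}$ and suppose that $|x^2-AB|\geqslant\CC^{5\ve}Z^2$. Partition the range of $s$ smoothly into intervals of length $1/Z$. On each of them $f'$ varies by $O(\CC^{\ve}Z)$. If $|f'|\geqslant\CC^{2\ve}Z$ on the interval, integrate by parts in $s$. Otherwise the identity
$$4(x^2-AB)=s^2f'^2-f^2-4xf$$
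forces $|f|\gg\CC^{2\ve}$ there, and we integrate by parts in $r$.

(2) Each application of $x\,\partial/\partial x$ produces $x$ times an integral of the same shape, so it suffices to take $i=0$. The $r$-integral is a Schwartz function of $f(s)$ depending smoothly on $s$. One partial integration against $s^{-2it}$ gives
$$I\ll\frac1T\int_{s\asymp1}\Big(1+\frac{|f'(s)|}{1+f(s)^2}\Big)\nd s\ll\frac1T,$$
as $f$ has at most two intervals of monotonicity. If $x/T$ is large, the second derivative test in $y_1$ also gives $I\ll x^{-1/2}$.

(3) Here $T\gg\CC^{\ve}$, and the first assertion follows by partial integration. Put $\theta=t/2\pi$. The phase divided by $\theta$ is a small perturbation of $Ay_1/\theta-\log y_1+By_2/\theta+\log y_2$, which has a unique, non-degenerate critical point. So the stationary phase expansion with parameters \cite[Theorem 7.7.6]{Hor} applies. With $w=x\sqrt{y_1y_2}$, the critical point satisfies $Ay_1=w+\theta$ and $By_2=w-\theta$, whence $w^2/\theta^2=x^2/(x^2-AB)$. The critical value is $\theta\log|A/B|-2\theta\artanh(w/\theta)$.
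\end{proof}

\subsection{The terms with $\nu=0$}

For these $\mu=0$ and $ad=\ell$, so there are $O(1)$ pairs $(a,d)$. We have $\mathfrak C\ll(\ell_1,\ell_2)R_p^2p^{\kappa}$, $\mathcal J\ll1/T\sqrt{D_{\infty}}$, and $c=qp^{\kappa}c'$. Their contribution to $\Sigma$ is therefore
$$\preceq\frac{N^2L^2R_p^2}{q^2T\sqrt{D_{\infty}}}\preceq\frac{NL^2}R\preceq NL.$$
This is absorbed by the first term of \eqref{eq:start}.

\subsection{Separation of variables}

Split the terms with $\nu\neq0$ into $\preceq1$ \emph{pieces} by fixing $j$, the valuation $\sigma$ of $a$ at $p$, and dyadic ranges $c'\sim C$, $a\sim a_0$, $d\sim d_0$. If $\mu\geqslant1$, then $\sigma=0$. On a piece,
$$x\asymp K:=NL/p^jC\gg D_{\infty}.$$
Put
$$X_p=Q,\qquad X_{\infty}=(1+T/K)^2,\qquad X=YX_pX_{\infty},\qquad X'=QY(T^2+K)/K^2\ll X.$$
By Lemma \ref{lem:I} (1) we may assume that $a_0d_0\preceq X$ and restrict the sum to $\nu\preceq X'$.

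Call the place $p$ \emph{regular} if $\mu\geqslant1$, and the place $\infty$ regular if $K\leqslant T\CC^{-\ve}$. Let
$$J_p=p^j/D_p,\qquad J_{\infty}=K/D_{\infty}.$$
Then $J_v\gg1$, and $X_v\asymp(R_v/J_v)^2$ at a regular place. We now remove from $\mathfrak K$ and $\mathcal J$ all factors that depend on only one of $a$, $d$, $c'$, $\nu$, $\ell$. This leaves two bounded kernels $k_p(\nu,\ell)$ and $k_{\infty}(\nu,\ell)$.

Suppose that $p$ is regular. Split the sum according to the common square class $\epsilon\in\ZZ_p^{\times}$ of $\ell$ and $\nu$, and the sign of $w$. Fix a square root on the unit squares whose value modulo $p$ depends only on its argument modulo $p$. The Legendre symbol in Lemma \ref{lem:K} (1) factors, and we are left with $p^{j/2}$ times
\begin{equation}\label{eq:kp}
k_p(\nu,\ell)=\psi\Big(\frac{2\omega}q\artanh\frac{\pm p^{\mu}\sqrt{\epsilon\ell}}{\sqrt{\epsilon\nu}}\Big),
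\end{equation}
extended by zero outside the square class. If $p$ is irregular, we are left with $R_p^2E(\nu)$ times a bounded function $k_p$ of period $qp^{\sigma+\kappa}$ in $\nu$.

As for $\mathcal J$, put $A_0=Ka_0/\sqrt{QY}$ and $B_0=Kd_0/\sqrt{QY}$. Replace $y_1$ by $y_1A_0/A$ and $y_2$ by $y_2B_0/B$. This produces the factor $(A_0/A)^{1-it}(B_0/B)^{1+it}$ and changes $(A,B,x)$ into $(A_0,B_0,x')$, where
$$x'=\sqrt{A_0B_0Q\ell/(Q\ell-\nu)}\asymp K.$$
Insert fixed smooth cut-offs in $y_1,y_2$, and write $V(y_1A_0/A)$ and $V(y_2B_0/B)$ as Mellin integrals. The powers of $A/A_0=(a/a_0)(C/c')$ and of $B/B_0$ separate. The Mellin transform of $V$ decays rapidly, while all estimates below are polynomial in the Mellin variables, so we may regard those variables as fixed. We are left with $K^{-1/2}(T^2+K)^{-1/2}$ times
$$k_{\infty}(\nu,\ell)=(T^2+K)^{1/2}\,V_0\Big(\frac{Q\ell-\nu}{a_0d_0}\Big)I(A_0,B_0,x').$$
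Here $V_0\in C_c^{\infty}(0,\infty)$ equals $1$ on $[1,4]$, and $I$ has the form \eqref{eq:I}. By Lemma \ref{lem:I} (2),
\begin{equation}\label{eq:kder}
(\partial/\partial\nu)^ik_{\infty}\ll_i(K/|a_0d_0|)^i.
\end{equation}
If $\infty$ is regular, Lemma \ref{lem:I} (3) allows us to take
\begin{equation}\label{eq:kinf}
k_{\infty}(\nu,\ell)=e\Big(-\frac{|t|}{\pi}\artanh\sqrt{Q\ell/\nu}\Big)W_{\ell}(\nu),
\end{equation}
with $W_{\ell}$ inert and supported on positive $\nu\asymp X$.

\begin{lem}\label{lem:piece}
A piece contributes $\preceq G_pG_{\infty}(1+L\mathcal E^{1/6})$ to $D|\Sigma|/NL^2$. Here
$$G_{\infty}=\frac{D_{\infty}}{\sqrt K}\Big(1+\frac TK\Big),\qquad G_p=\begin{cases}Qp^{j/2}/R_p&\text{if $p$ is regular},\\R_p\min(1,p^{(\gamma_0-\kappa)/2})&\text{otherwise},\end{cases}$$
and $\mathcal E$ is any upper bound for $\tr(\MM\MM^*)^3/p^{2\sigma}XY^5$ that holds for the matrices
$$\MM(\nu,\nu-Q\ell)=\mathsf C(\ell)\,k_p(\nu,\ell)\,k_{\infty}(\nu,\ell),$$
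with $\mathsf C$ bounded and supported on the integers $\ell\in[Y,4Y]$ prime to $p$.
\end{lem}

\begin{proof}
Let $\mathsf B_0(\nu)$ be $p^{j/2}$ if $p$ is regular and $R_p^2E(\nu)$ otherwise, restricted to non-zero multiples $\nu\preceq X'$ of $p^{\kappa}$. Sorting $\nu$ by the value of $E(\nu)$ gives $\sum E(\nu)^2\preceq X'\min(1,p^{\gamma_0-\kappa})$. So in both cases $\|\mathsf B_0\|_2\preceq\sqrt{X'}\,G_pR_p/Q$. The scalar factor in front of the piece is
$$\Theta=\frac D{NL^2}\cdot\frac{N^2}{qp^jC}\cdot\frac1{\sqrt{K(T^2+K)}}=\frac{D_{\infty}}{R_pL^3}\Big(\frac K{T^2+K}\Big)^{1/2},$$
and hence $\Theta L\sqrt X\|\mathsf B_0\|_2\preceq G_pG_{\infty}$.

First replace $\mathfrak r$ by $1$. By \eqref{eq:r} this affects only terms with $(\ell,\nu)>1$. For fixed $\nu\neq0$, the sum of $(\ell_1,\ell_2)$ over such $\ell_1,\ell_2$ is $\preceq L$, and $\nu,\ell$ determine $a,d,c'$ up to $\preceq1$ choices. The error is thus $\preceq\Theta L\|\mathsf B_0\|_1\preceq G_pG_{\infty}$.

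Now collect the factorizations $-ad=n$, the divisors $c'$ of $\nu$, and the factorizations $\ell_1\ell_2=\ell$. The piece becomes $\Theta\sum\mathsf B(\nu)\MM(\nu,n)\mathsf A(n)$. Here $\mathsf B\preceq\mathsf B_0$, and $\mathsf A\preceq1$ is supported on non-zero multiples $n\preceq X$ of $p^{\sigma}$. By Lemma \ref{lem:band} this is
$$\preceq\Theta Y^{1/6}(X/p^{\sigma})^{1/3}\|\mathsf B_0\|_2(p^{2\sigma}XY^5\mathcal E)^{1/6}\preceq G_pG_{\infty}L\mathcal E^{1/6}.\qedhere$$
\end{proof}

\section{Application of Poisson summation to the trace}\label{sec:trace}

In this section $\ell_1,\dots,\ell_6$ are integers in $[Y,4Y]$ prime to $p$, lying in the square class $\epsilon$ if $p$ is regular. Expanding the trace, we get
\begin{equation}\label{eq:trace}
\tr(\MM\MM^*)^3\ll\sum_{\ell_1+\ell_3+\ell_5=\ell_2+\ell_4+\ell_6}\Big|\sum_{\nu\in\ZZ}F_p(\nu)F_{\infty}(\nu)\Big|,
\end{equation}
where
$$F_v(\nu)=\prod_{i=1}^3k_v(\nu+Qs_i,\ell_{2i-1})\overline{k_v(\nu+Qs_i,\ell_{2i})},\qquad s_1=0,\quad s_2=\ell_3-\ell_2,\quad s_3=\ell_6-\ell_1.$$
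If $p$ is regular, we redefine $F_p$ as the sum of these products over both signs in \eqref{eq:kp}. This is allowed because the trace is non-negative for each sign.

\subsection{The phase}

Let $v$ be regular. For $v=p$ put $x_i=\sqrt{\epsilon\ell_i}$, $\varrho=p^{\mu}$, and $\rho^2=\epsilon\nu$. For $v=\infty$ put $x_i=\sqrt{\ell_i/Y}$, $\varrho=K/T$, and $\rho=\varrho\sqrt{\nu/QY}$. In both cases $|x_i|_v\asymp|\rho|_v\asymp1$, $|\varrho|_v=J_v/R_v$, and
\begin{equation}\label{eq:quad}
x_1^2-x_2^2+x_3^2-x_4^2+x_5^2-x_6^2=0.
\end{equation}
By \eqref{eq:kp} and \eqref{eq:kinf},
$$F_p(\nu)=\sum_{\substack{\rho\in\ZZ_p^{\times}\\\rho^2=\epsilon\nu}}\psi\Big(\frac{2\omega}q\Phi(\rho)\Big),\qquad F_{\infty}(\nu)=e\Big(-\frac{|t|}{\pi}\Phi(\rho)\Big)W(\nu),$$
with $W$ inert and supported on $\nu\asymp X$. The phase $\Phi$ is the alternating sum of the six terms
$$\artanh\frac{\varrho x_i}{\rho\sqrt{1+\varrho^2s/\rho^2}}=\frac{\varrho x_i}{\rho}+\frac{\varrho^3}{\rho^3}\Big(\frac{x_i^3}3-\frac{x_is}2\Big)+\cdots,$$
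in which $s=0$ for $i=1,2$, $s=x_3^2-x_2^2$ for $i=3,4$, and $s=x_6^2-x_1^2$ for $i=5,6$. Thus $\Phi(\rho)=\sum_{n\geqslant0}Z_n(\varrho/\rho)^{2n+1}$, where
\begin{align*}
Z_0&=x_1-x_2+x_3-x_4+x_5-x_6,\\
Z_1&=\frac13\sum_{i=1}^6(-1)^{i-1}x_i^3-\frac12(x_3^2-x_2^2)(x_3-x_4)-\frac12(x_6^2-x_1^2)(x_5-x_6).
\end{align*}
At the place $p\geqslant5$ we have $Z_0,Z_1\in\ZZ_p$ and $|Z_n|_p\leqslant2n+1$.

\begin{lem}\label{lem:factor}
In $\ZZ[1/6][x_1,\dots,x_6]$ we have
$$Z_1\equiv-\frac12(x_1-x_2)(x_3-x_2)(x_1-x_6)+\frac{x_4+x_5}4\sum_{i=1}^6(-1)^{i-1}x_i^2\pmod{Z_0}.$$
\end{lem}

\begin{proof}
Work on $Z_0=0$, and let $\Delta$ be the last sum. Adding $y$ to all the $x_i$ increases both sides by $y\Delta/2$, so we may assume that $x_2=0$. Write
$$(x_1,x_3,x_4,x_5,x_6)=(a,\ b,\ b-u,\ -c-u,\ a-c).$$
Then $\Delta=2(bu+cu+ac)$ and $2Z_1=b^2u-c^2(a+u)-u\Delta$. Hence $2Z_1+abc=(b-c-2u)\Delta/2$, which is the claim.
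\end{proof}

\subsection{Bounds for the Fourier transforms}

Define
$$P_v=R_v\Lambda_v^{1/2}J_v^3\ \text{ if $v$ is regular},\qquad P_p=qp^{\kappa},\ \ P_{\infty}=K\ \text{ otherwise.}$$
Let $\mathcal S$ be the set of regular places with $(R_v/J_v)^5>\CC_v$. Put
$$z_v=\big(1+D_v|Z_0|_v+\Lambda_v|Z_1|_v\big)^{-1/2}\ \text{ for }v\in\mathcal S,\qquad z_v=1\ \text{ for }v\notin\mathcal S.$$

\begin{lem}\label{lem:Fp}
The function $F_p$ has a period $p^h$ for which $\widehat F_p(k)=p^{-h}\sum_{\nu\,(\mathrm{mod}\,p^h)}F_p(\nu)e(k\nu/p^h)$ satisfies $\widehat F_p(0)\ll z_p$, and $\widehat F_p(k)\ll p^{\sigma-h}P_p$ for all $k$.
\end{lem}

\begin{proof}
If $p$ is irregular, use the period $qp^{\sigma+\kappa}$ and the trivial bound. Let $p$ be regular, and write $2\omega\Phi/q=\alpha\rho^{-1}+\beta\rho^{-3}+\cdots$. Then $|\alpha|_p=D_pJ_p|Z_0|_p$ and $|\beta|_p=\Lambda_pJ_p^3|Z_1|_p$. All coefficients after the first have absolute value at most $\Lambda_pJ_p^3$. So $p^h=\max(p,\Lambda_pJ_p^3,|\alpha|_p)$ is a period, and
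$$p^h\widehat F_p(k)=\sumx_{\rho\,(\mathrm{mod}\,p^h)}\psi\Big(\frac{2\omega}q\Phi(\rho)+\frac{k\rho^2}{\epsilon p^h}\Big).$$
If $p^h=\max(p,\Lambda_pJ_p^3)$, then $p^h\leqslant P_p$ by \eqref{eq:par}, and the trivial bound suffices. Otherwise $h\geqslant2$, and $p^h$ times the phase is $u/\rho+k\rho^2/\epsilon$ modulo $p$, with $u$ a unit. This has at most three critical points, all simple since $p>3$. Lemma \ref{lem:padic} bounds the sum by $3p^{h/2}\leqslant3\sqrt{D_pJ_p}\leqslant3P_p$.

If $p\in\mathcal S$, then $5\mu>\gamma$, so all coefficients after the second are integral. Hence $\widehat F_p(0)$ is at most the absolute value of the average of $\psi(\alpha y+\beta y^3)$ over $y\in\ZZ_p^{\times}$. This is $O(\max(1,|\alpha|_p,|\beta|_p)^{-1/2})$. Indeed, if the maximum is $p$ we use Weil's bound. If it is larger we use Lemma \ref{lem:padic}, since a non-zero polynomial $u+3u'y^2$ over $\mathbb F_p$ has no multiple root in $\mathbb F_p^{\times}$.
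\end{proof}

\begin{lem}\label{lem:Finf}
The Fourier transform of $F_{\infty}$ satisfies $\widehat F_{\infty}(0)\preceq Xz_{\infty}$, and $\sum_{k\neq0}|\widehat F_{\infty}(k/p^h)|\preceq p^hP_{\infty}$ for all $h\geqslant0$.
\end{lem}

\begin{proof}
If $\infty$ is irregular, \eqref{eq:kder} gives $\widehat F_{\infty}(y)\ll|a_0d_0|(1+|a_0d_0y|/K)^{-2}$, and both claims follow. If it is regular, the phase is $\alpha\rho^{-1}+\beta\rho^{-3}+O(T\varrho^5)$, with the same bound for the derivatives of the error. Here $|\alpha|\asymp D_{\infty}J_{\infty}|Z_0|$ and $|\beta|\asymp\Lambda_{\infty}J_{\infty}^3|Z_1|$. With $\Omega=|\alpha|+\Lambda_{\infty}J_{\infty}^3$, partial integration gives
$$\widehat F_{\infty}(y)\ll_iX(1+X|y|/\Omega)^{-i}.$$
If $\alpha\ll\Lambda_{\infty}J_{\infty}^3$, the sum over $k$ is $O(p^h\Omega)=O(p^hP_{\infty})$. Otherwise the second derivative test also gives $\widehat F_{\infty}(y)\ll X\Omega^{-1/2}$, and the sum is $\preceq p^h\Omega^{1/2}\ll p^hP_{\infty}$.

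If $\infty\in\mathcal S$, then $T\varrho^5<1$, so the error term can be moved into the weight. Thus $\widehat F_{\infty}(0)=X\int W_1(y)e(\alpha y+\beta y^3)\nd y$, with $W_1$ inert and supported on $y\asymp1$. Use the first derivative test if $|\alpha/\beta|$ is large, and the second derivative test otherwise.
\end{proof}

By Poisson summation and the last two lemmas,
\begin{equation}\label{eq:nusum}
\sum_{\nu}F_p(\nu)F_{\infty}(\nu)=\sum_{k\in\ZZ}\widehat F_p(k)\widehat F_{\infty}(k/p^h)\preceq Xz_pz_{\infty}+p^{\sigma}P_pP_{\infty}.
\end{equation}

\subsection{The counting problem}

Let $\Lambda_{\mathcal S}$ and $D_{\mathcal S}$ be the products of $\Lambda_v$ and $D_v$ over $v\in\mathcal S$.

\begin{lem}\label{lem:count}
Summing over the tuples in \eqref{eq:trace}, we have
$$\sum z_pz_{\infty}\preceq Y^3+Y^4\Lambda_{\mathcal S}^{-1/2}+Y^5D_{\mathcal S}^{-1/2}.$$
\end{lem}

\begin{proof}
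All products below are over $v\in\mathcal S$. For an integer $h\ll Y$ put $\|h\|_p=|h|_p$ and $\|h\|_{\infty}=|h|/Y$. Our choice of square roots ensures that $|x_i-x_k|_v\asymp\|\ell_i-\ell_k\|_v$. Sorting $h$ by its valuation at $p$ gives
\begin{equation}\label{eq:havg}
\sum_{0<|h|\ll Y}\prod\|h\|_v^{-\theta}\preceq Y\qquad(0\leqslant\theta\leqslant1).
\end{equation}
Let
$$h_1=\ell_1-\ell_2,\qquad h_2=\ell_3-\ell_2,\qquad h_3=\ell_1-\ell_6,\qquad h=\ell_4-\ell_5=h_2+h_3.$$
A tuple is determined by $\ell_1,h_1,h_2,h_3,\ell_5$. By \eqref{eq:quad} and Lemma \ref{lem:factor},
\begin{equation}\label{eq:zb}
z_pz_{\infty}\ll w:=\prod\big(1+\Lambda_v\|h_1\|_v\|h_2\|_v\|h_3\|_v\big)^{-1/2}.
\end{equation}
If $h=0$, then $h_3=-h_2$. By \eqref{eq:havg} and \eqref{eq:zb}, these tuples contribute $\preceq Y^3+Y^4\Lambda_{\mathcal S}^{-1/2}$, the first term coming from $h_1h_2=0$.

Now fix $\ell_1,h_1,h_2,h_3$ with $h\neq0$, and let $\ell_5$ vary. At each $v\in\mathcal S$, the number $y=x_4-x_5$ differs from $-Z_0$ by a constant, and $\eta=x_4^2-x_5^2$ is constant. We have $|y|_v\asymp|\eta|_v\asymp\|h\|_v$ and $2x_5=\eta/y-y$. Hence any two values of $\ell_5$ with $D_v|Z_0|_v\ll W_v$ differ by $O(W_v/D_v\|h\|_v)$ in the norm $\|\cdot\|_v$. So, given $W_v\geqslant1$, the number of $\ell_5$ with $1+D_v|Z_0|_v\sim W_v$ for all $v\in\mathcal S$ is
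$$\ll1+Y\prod\min\Big(1,\frac{W_v}{D_v\|h\|_v}\Big)\leqslant1+Y\prod\Big(\frac{W_v}{D_v\|h\|_v}\Big)^{1/2}.$$
For these $\ell_5$ we have $z_pz_{\infty}\ll\min(w,\prod W_v^{-1/2})$. Summing over dyadic $W_v$ gives
$$\sum_{\ell_5}z_pz_{\infty}\preceq w+YD_{\mathcal S}^{-1/2}\prod\|h\|_v^{-1/2}.$$
Finally sum over $\ell_1,h_1,h_2,h_3$ using \eqref{eq:havg}. In the sum of $w$, the terms with $h_1h_2h_3=0$ give $O(Y^3)$.
\end{proof}

By \eqref{eq:L} and \eqref{eq:par}, $Y\geqslant\Lambda_{\mathcal S}^{7/10}$ and $D_{\mathcal S}\geqslant\Lambda_{\mathcal S}^3$. So the bound in Lemma \ref{lem:count} is $O(Y^5\Lambda_{\mathcal S}^{-6/5})$. Combining this with \eqref{eq:trace} and \eqref{eq:nusum}, we may take in Lemma \ref{lem:piece}
\begin{equation}\label{eq:E}
\mathcal E\preceq\prod_{v\in\mathcal S}\Lambda_v^{-6/5}+\prod_{v=p,\infty}\frac{P_v}{\Lambda_v^{7/10}X_v}.
\end{equation}

\section{Proof of Theorem \ref{thm:sum}}

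We claim that, for every piece,
\begin{equation}\label{eq:claim}
G_pG_{\infty}\preceq R^2\Lambda^{1/2},\qquad G_pG_{\infty}\mathcal E^{1/6}\preceq R^2\Lambda^{3/10}.
\end{equation}
Both terms in \eqref{eq:E} are products over the places, so we check this one place at a time.

Let $v$ be irregular. Then $X_v\geqslant1$ and $P_v\gg1$, so it suffices to show that $G_vP_v^{1/6}\preceq R_v^2$. Since $q\leqslant R_p^4$ and $p^{\gamma_0}\leqslant R_p^2$, and since $K>T\CC^{-\ve}$, we have respectively
$$G_pP_p^{1/6}\leqslant R_p(qp^{\gamma_0})^{1/6}\leqslant R_p^2,\qquad G_{\infty}P_{\infty}^{1/6}\preceq D_{\infty}K^{-1/3}\preceq T^{5/12}\leqslant R_{\infty}^2.$$

Let $v$ be regular. Then
$$G_v\asymp R_v^2\Lambda_v^{1/2}J_v^{-3/2},$$
which gives the first bound in \eqref{eq:claim}. For the second term of \eqref{eq:E}, the inequality $\Lambda_v\leqslant R_v$ yields
$$\frac{P_v}{\Lambda_v^{7/10}X_v}\asymp\frac{J_v^5}{\Lambda_v^{1/5}R_v}\leqslant\frac{J_v^5}{\Lambda_v^{6/5}},$$
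and the sixth root of this, multiplied by $G_v$, is $O(R_v^2\Lambda_v^{3/10})$. For the first term of \eqref{eq:E}, we have $G_v\Lambda_v^{-1/5}\ll R_v^2\Lambda_v^{3/10}$ if $v\in\mathcal S$. If $v\notin\mathcal S$, then $J_v^5\geqslant R_v^2/\Lambda_v\geqslant\Lambda_v$, so that already $G_v\ll R_v^2\Lambda_v^{1/5}$. This proves \eqref{eq:claim}.

By \eqref{eq:L}, \eqref{eq:start}, Lemma \ref{lem:piece}, and \eqref{eq:claim},
$$\mathfrak S^2\preceq\frac{R^2\Lambda}L+R^2\Lambda^{1/2}+LR^2\Lambda^{3/10}\preceq R^2\Lambda^{13/20}=\CC^{2/3}\Lambda^{-1/60}.$$
This is Theorem \ref{thm:sum}.

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}\label{sec:last}

As $p\nmid M$, the function $L(s,g\otimes\chi)$ is entire of conductor $Mq^2$. Its analytic conductor at $1/2+it$ is $\asymp_g\CC^2$. Apply the approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK} and a smooth dyadic partition of unity, and take the complex conjugate of the dual sum. This gives
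$$L(1/2+it,g\otimes\chi)\preceq1+|S(N)|/\sqrt N$$
for some $N\leqslant\CC^{1+\ve}$ and some $V\in C_c^{\infty}[1,2]$ with $V^{(i)}\ll_{i,g}1$. Theorem \ref{thm:main} now follows from Theorem \ref{thm:sum}. Corollary \ref{cor} follows by taking square roots in the Eisenstein case.

\begin{thebibliography}{HMSS}

\bibitem[BH]{BH} V. Blomer and G. Harcos, \emph{Hybrid bounds for twisted $L$-functions}, J. Reine Angew. Math. 621 (2008), 53--79.

\bibitem[BJN]{BJN} V. Blomer, S. Jana, and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023), 1173--1234.

\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 561--605.

\bibitem[BMN]{BMN} A. R. Booker, M. B. Milinovich, and N. Ng, \emph{Subconvexity for modular form $L$-functions in the $t$ aspect}, Adv. Math. 341 (2019), 299--335.

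\bibitem[Bou]{Bourgain} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. 30 (2017), 205--224.

\bibitem[Byk]{Byk} V. A. Bykovski\u{\i}, \emph{A trace formula for the scalar product of Hecke series and its applications}, J. Math. Sci. 89 (1998), 915--932.

\bibitem[DFI]{DFI} W. Duke, J. Friedlander, and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993), 1--8.

\bibitem[GLQ]{GLQ} Z. Gao, S. Luo, and Z. Qi, \emph{Hybrid Weyl-type bound for $p$-power twisted $\mathrm{GL}(2)$ $L$-functions}, arXiv preprint, 2023.

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978), 471--542.

\bibitem[GM]{GM} A. Ghosh and K. Mallesham, \emph{Sub-Weyl strength bounds for twisted $\mathrm{GL}(2)$ short character sums}, arXiv preprint.

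\bibitem[GGX]{GGX} M. Gilula, P. T. Gressman, and L. Xiao, \emph{Higher decay inequalities for multilinear oscillatory integrals}, Math. Res. Lett. 25 (2018), 819--842.

\bibitem[Goo]{Good} A. Good, \emph{The square mean of Dirichlet series associated with cusp forms}, Mathematika 29 (1982), 278--295.

\bibitem[GuM]{GuM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.

\bibitem[HMQ]{HMQ} R. Holowinsky, R. Munshi, and Z. Qi, \emph{Beyond the Weyl barrier for $\mathrm{GL}(2)$ exponential sums}, Adv. Math. 426 (2023).

\bibitem[HMSS]{HMSS} R. Holowinsky, R. Munshi, P. Sharma, and J. Streipel, \emph{Sub-Weyl bound for $\mathrm{GL}(2)$ via trivial delta}, arXiv:2503.00656.

\bibitem[H\"or]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

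\bibitem[Li]{Li} Xiaochun Li, \emph{Bilinear Hilbert transforms along curves, I: The monomial case}, Anal. PDE 6 (2013), 197--220.

\bibitem[Mil]{Mil} D. Mili\'cevi\'c, \emph{Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli}, Compos. Math. 152 (2016), 825--875.

\bibitem[MS]{MS} R. Munshi and S. K. Singh, \emph{Weyl bound for $p$-power twist of $\mathrm{GL}(2)$ $L$-functions}, Algebra Number Theory 13 (2019), 1395--1413.

\bibitem[PY]{PY} I. Petrow and M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound}, Duke Math. J. 172 (2023), 1879--1960.

\end{thebibliography}

\end{document}
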